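\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\X}{\mathsf X}
\newcommand{\sfd}{\mathsf d}
\newcommand{\mm}{\mathsf m}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Reg}{\mathcal R}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\Scal}{\mathbf{Scal}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1.}}

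\begin{document}
\title[Scalar curvature on RCD spaces]{The scalar curvature measure of non-collapsed RCD spaces and its stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ricci tensor of an $\RCD$ space does not charge sets of zero capacity, so its trace misses part of the scalar curvature. We construct the missing part on the regular set of every non-collapsed $\RCD$ space, and we prove that the resulting measure $\Scal$ is stable. If manifolds with Ricci curvature bounded from below converge without collapsing, then every weak limit of their scalar curvatures equals $\Scal$ on the regular set of the limit.

In particular, total scalar curvature is continuous in the Gromov--Hausdorff topology on closed $n$-manifolds with a common lower Ricci bound. This was known under a lower bound on the sectional curvature.
\end{abstract}
\maketitle
\tableofcontents

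\section*{Introduction}
On a surface with curvature bounded from below, the Gauss curvature is a measure that varies continuously under non-collapsed Gromov--Hausdorff convergence \cite{AZ}. This is a rigidity phenomenon: curvature contains two derivatives of the metric, and the convergence controls none. We study the same phenomenon for the scalar curvature $R$ in higher dimension, assuming only a lower Ricci bound. Three lines of work lead to this problem.
\begin{itemize}
\item[i)] \textbf{Lower sectional bounds.} Building on \cite{Pe}, Lebedeva and Petrunin \cite{LP} proved that along a non-collapsing convergent sequence the measures $R\,\vol$ converge to a measure that depends only on the limit space. Their proof uses convexity and DC calculus, which are not available under Ricci bounds.
\item[ii)] \textbf{Lower Ricci bounds.} Naber \cite[Conjecture 2.20]{Na} conjectured that $R\,\vol$ still converges, and proposed a form for the limit. Convergence under two-sided Ricci bounds is studied in \cite{Ho}. An $L^1$ bound in the K\"ahler case is proved in \cite{JL}, while such bounds fail under collapse \cite{HZ,Xu}. To our knowledge, convergence was open even when the limit is a smooth manifold.
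\item[iii)] \textbf{Curvature of $\RCD$ spaces.} Brena and Gigli \cite{BG} gave a polar decomposition of the Ricci tensor of \cite{Gi}, and thereby defined its trace. They pointed out that this trace ignores sets of zero capacity, and so cannot serve as scalar curvature without a correction. (A different approach to scalar curvature is in \cite{FHS}. The question on sectional curvature recalled in \cite{BG} is answered in the preprint \cite{OAI}, which we do not use.)
\end{itemize}
We find the correction, and prove convergence, on the regular set $\Reg(\X)$. This is the set of points at which every tangent cone is $\RR^n$.

\begin{mainthm}
Let $n\ge3$ and $K\in\RR$. Every non-collapsed $\RCD(K,n)$ space $\X$ carries a canonical signed measure $\Scal_\X$, concentrated on $\Reg(\X)$ and finite near each point of $\Reg(\X)$, with the following properties.
\begin{itemize}
\item[i)] $\Scal_\X=(\tr\Ric)\mres\Reg(\X)+\mathbf S$, where $\mathbf S\ge0$ is concentrated on a set of zero capacity. On open sets that are smooth Riemannian manifolds, $\Scal_\X=R\,\vol$.
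\item[ii)] Let $\X_i\to\X$ be a pointed Gromov--Hausdorff convergent sequence of non-collapsed $\RCD(K,n)$ spaces. There is an open set $U\supseteq\Reg(\X)$ on which the measures $\Scal_{\X_i}$ are locally uniformly bounded. Every weak limit $\nu$ in $U$ of a subsequence satisfies $\nu\mres\Reg(\X)\le\Scal_\X$. If $\HH^{n-2}(\X_i\setminus\Reg(\X_i))=0$ for all $i$, in particular if the $\X_i$ are smooth manifolds, then
\[
\nu\mres\Reg(\X)=\Scal_\X .
\]
\end{itemize}
\end{mainthm}

\begin{maincor}
Let $M_i$ be closed $n$-manifolds with $\mathrm{Ric}_i\ge Kg_i$ that converge in the Gromov--Hausdorff sense to a closed Riemannian $n$-manifold $(M,g)$. Then $R_i\,\vol_i\rightharpoonup R\,\vol$, and in particular
\[
\int_{M_i}R_i\dd\vol_i\longrightarrow\int_MR\dd\vol .
\]
If $\mathrm{Ric}_M=Kg$, then $\int_{M_i}|\mathrm{Ric}_i-Kg_i|\dd\vol_i\to0$.
\end{maincor}

We add some comments on the statement and on the proof.
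\begin{itemize}
\item[-] Lower bounds on $R$ survive $C^0$ limits of metrics \cite{Gr,Ba}, but that is only a semicontinuity statement. The Corollary says that no scalar curvature is lost either.
\item[-] The term $\mathbf S$ does occur. Take $e^{2f}|\mathrm dz|^2$ on $\RR^2$, where $-\Delta f$ is a small atomless positive measure on a compact polar set, and multiply by $\RR^{n-2}$. All points are regular. Mollifying $f$ and using ii), we get $\Scal=\mathbf S=-2\Delta f\otimes\mathcal L^{n-2}$.
\item[-] The inequality in ii) can be strict, as polyhedral approximations show. We claim nothing about the part of $\nu$ on the singular set of $\X$.
\item[-] In harmonic coordinates $u$, the Bochner energy $\mathrm{Ric}(\nabla u,\nabla u)+|\hess u|^2$ is a Laplacian, and so passes to the limit. There are two obstacles. The Hessians need not converge strongly, and the coordinates degenerate where curvature concentrates. We show that these two effects cancel.
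\item[-] Degeneration is mostly produced along necks, where $n-2$ coordinates are almost parallel. There we compute the curvature by the Gauss--Bonnet formula on the level sets of these coordinates. The key point is that they stay non-degenerate on almost all of the curvature, although necks can be arbitrarily long (Lemmas \ref{active} and \ref{neck}).
\item[-] The transformation theorem, and the idea of splitting with an error linear in the pinching of a monotone quantity, are due to Cheeger, Jiang and Naber \cite{CJN}. Curvature is computed on level sets in \cite{Pe,CN,St,LP}. Stopping times and Carleson estimates are used in the spirit of \cite{DS}.
\end{itemize}

\section{Preliminaries}
\subsection{Calculus and Ricci tensor}
Throughout, $n\ge3$ and $(\X,\sfd,\mm)$ is an $\RCD(K,n)$ space with $\mm=\HH^n$ \cite{DPG}. We fix $\kappa>0$ with $K\ge-\kappa$. The constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $n$. Integrals are taken with respect to $\mm$ unless we say otherwise.

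We use the calculus of \cite{Gi} and the standard tools of the theory: volume and Laplacian comparison, the Poincar\'e inequality, gradient estimates for solutions of $\Delta f=\mathrm{const}$, and cut-off functions with bounded Laplacian. We also use volume convergence \cite{DPG}, the identity $\Delta=\tr\hess$ \cite{Han}, and the strong convergence of gradients of convergent harmonic functions \cite{AH}.

\begin{thm}[\cite{BG}]\label{bg}
There are a $\sigma$-finite measure $|\Ric|\ll\mathrm{Cap}$ and a symmetric tensor field $\omega$, defined up to sets of zero capacity, such that $\Ric(X,Y)=\omega\cdot(X\otimes Y)|\Ric|$ for $X,Y\in H^{1,2}_H(T\X)$. Moreover $\omega|\Ric|\ge K\mathrm g\,\mm$, and the capacitary tangent module has dimension at most $n$.
\end{thm}

We put $\tr\Ric=(\tr\omega)|\Ric|$. Combine the theorem with the formula for the total mass of $\Ric$ in \cite[Theorem 3.6.7]{Gi}. For bounded $X,Y\in H^{1,2}_H(T\X)$ and bounded $\psi\in H^{1,2}(\X)$ this gives
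\begin{equation}\label{yano}
\int\psi\dd\Ric(X,Y)=\int\dive(\psi X)\dive Y-\tr\big(\nabla(\psi X)\circ\nabla Y\big).
\end{equation}
For harmonic functions $v,z$ on an open set we define the measure
\begin{align*}
E(v,z)&=\Ric(\nabla v,\nabla z)+(\hess v\cdot\hess z+2\kappa\nabla v\cdot\nabla z)\mm\\
&=\tfrac12\Delta(\nabla v\cdot\nabla z)+2\kappa\,\nabla v\cdot\nabla z\,\mm .
\end{align*}
This bilinear form is positive semidefinite, and $e(v):=E(v,v)\ge(|\hess v|^2+\kappa|\nabla v|^2)\mm$. By \eqref{yano},
\begin{equation}\label{holonomy}
\Big|\int\varphi\dd E(v,z)\Big|\le\int\big(|\nabla\varphi||\hess v|+2\kappa|\varphi||\nabla v|\big)|\nabla z| .
\end{equation}

For a harmonic map $w$ we write $G(w)^{ab}=\nabla w^a\cdot\nabla w^b$, $E(w)^{ab}=E(w^a,w^b)$ and $e(w)=\tr E(w)$. Note that $|\Delta G(w)|\lesssim e(w)$. Locally, the entries of $G(w)$ are differences of bounded functions whose Laplacian is bounded from below. Hence their averages on $B_r(y)$ converge as $r\to0$ for every $y$. We always use this representative, which is quasi-continuous.

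If $w$ has $n$ components and $G=G(w)$, Theorem \ref{bg} shows that on $\{G>0\}$
\begin{equation}\label{rho}
\rho:=\tr\Ric+2n\kappa\mm=\tr(G^{-1}E(w))-|H|^2\mm\ \ge0,
\end{equation}
where $|H|^2:=(G^{-1})_{ab}\hess w^a\cdot\hess w^b$. The function $|H|$ does not change if $w$ is composed with an invertible linear map.

\subsection{Charts}
For a harmonic map $u$ with values in $\RR^n$ we put
\[
A(x,r)=\fint_{B_r(x)}G(u),\qquad w_{x,r}=A(x,r)^{-1/2}(u-u(x)).
\]
\begin{defn}
A harmonic map $u:B_{3/\delta}(\bar x)\to\RR^n$ is a \emph{$\delta$-chart} if the following holds for all $x\in B_{1/\delta}(\bar x)$ and $r\in(0,1]$. The matrix $A(x,r)$ is invertible, and on $B=B_{r/\delta}(x)$ the map $w=w_{x,r}$ satisfies
\begin{gather*}
|\nabla w|\le n,\qquad\big||w(y)-w(z)|-\sfd(y,z)\big|\le\delta r,\\
\int_B|G(w)-I|+r^2e(w)(B)\le\delta r^n,\qquad\mm(B)\ge(1-\delta)\omega_n(r/\delta)^n .
\end{gather*}
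\end{defn}
In particular $\kappa\lesssim\delta$. The next statement combines the existence of splitting maps with the transformation theorem; see \cite[Section 7]{CJN} and \cite[Section 3]{BNS}.

\begin{prop}\label{transf}
Let $(\X_i,\bar x_i)\to(\RR^n,0)$, with $\kappa_i\to0$. There are harmonic maps $u_i$, defined on balls of diverging radii, that converge locally uniformly to a linear isometry. For every $\delta>0$, any such maps are $\delta$-charts for large $i$.
\end{prop}

Let $u$ be a $\delta$-chart with $\delta$ small. Then $|\nabla w_{x,r}|\lesssim(s/r)^{C\delta}$ on $B_s(x)$ for $r\le s\le1$. By Liouville's theorem, at a regular point $x$ every blow-up limit of $w_{x,r}/r$ is a linear isometry. So for any $\delta'>0$ and all small $r$, the map $w_{x,r}/r$ is a $\delta'$-chart on $(\X,\sfd/r)$. If $u$ is a limit of charts on spaces $\X_i$, the same is true on $\X_i$ for $i\ge i(r)$.

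Fix $p=2n/(2n-1)$. On the almost Euclidean balls considered here, the Dirichlet Green function is $\lesssim\sfd^{2-n}$, and in the interior its gradient is $\lesssim\sfd^{1-n}$. This yields the following lemma.

\begin{lem}\label{green}
Let $f\in H^{1,2}(B_r(x))$ have a finite measure as Laplacian, and put $M=r^{2-n}|\Delta f|(B_r(x))$. Write $f=f_0+f_1$, with $f_0$ harmonic and $f_1\in H^{1,2}_0(B_r(x))$. Then $|f_1(y)|\lesssim\int\sfd(y,\cdot)^{2-n}\dd|\Delta f|$, and
\[
\Big(\fint_{B_{r/2}(x)}(|f_1|+r|\nabla f_1|)^p\Big)^{1/p}\lesssim M,\qquad\sup_{B_{r/4}(x)}(|f_0|+r|\nabla f_0|)\lesssim\fint_{B_r(x)}|f|+M .
\]
\end{lem}

\subsection{Coverings}\label{cover}
Let $\mathcal A$ be a family of pairs $(y,t)$, with $y$ in a bounded set and $t\le1$ dyadic. Vitali's argument selects pairs $(y_j,t_j)\in\mathcal A$, with $t_1\ge t_2\ge\dots$, such that the balls $B_{2t_j}(y_j)$ are disjoint. Moreover each $(y,t)\in\mathcal A$ has $y\in B_{4t_j}(y_j)$ for some $j$ with $t_j\ge t$.

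Let $\zeta_j$ be a $t_j^{-1}$-Lipschitz cut-off that equals $1$ on $B_{4t_j}(y_j)$ and vanishes outside $B_{5t_j}(y_j)$. The \emph{partition associated with $\mathcal A$} is
\[
\xi_j=\zeta_j\prod_{i<j}(1-\zeta_i),\qquad\xi_0=\prod_j(1-\zeta_j).
\]
We discard the indices $j\ge1$ with $\xi_j\equiv0$, which does not affect the other functions. We have $\sum_{j\ge0}\xi_j=1$. If $(y,t)\in\mathcal A$, then $\xi_0(y)=0$, and $\xi_j(y)=0$ whenever $t_j<t$. Balls of equal radius have bounded overlap, so $\mathrm{Lip}\,\xi_j\lesssim\sum_{t\ge t_j}t^{-1}\lesssim t_j^{-1}$. Likewise $\mathrm{Lip}\,\xi_0\lesssim\sigma^{-1}$ if all the radii are at least $\sigma$.

Finally, let $\lambda$ be a Radon measure and $g\in L^1(\lambda)$. By the $5r$-covering lemma, the operator $g\mapsto\sup_{r\le1}\lambda(B_{5r}(x))^{-1}\int_{B_r(x)}|g|\dd\lambda$ is of weak type $(1,1)$. Therefore, for $\lambda$-a.e.\ $x$,
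\begin{equation}\label{diff}
\int_{B_{22r}(x)}|g-g(x)|\dd\lambda=o\big(\lambda(B_{128r}(x))\big)\qquad\text{as }r\to0 .
\end{equation}

\section{Main Part}
Put $L=4^{n+1}$ and $N=128L$. Until Section \ref{conclusion} we fix a $\delta$-chart $u$ centred at $\bar x$, where $\delta$ is small depending on $n$. In a \emph{pair} $(x,r)$, the radius is dyadic and at most $1$, and $x$ lies within a dimensional distance of $\bar x$. Sums over radii are sums over dyadic radii.

\subsection{Linear estimates}
We define $\theta(x,r)=r^{2-n}e(w_{x,r})(B_r(x))\le\delta$ and
\[
\Theta(x,1)=\sqrt\delta,\qquad\Theta(x,r)=\max\{\theta(x,r),2^{-1/2}\Theta(x,2r)\},\qquad m(x,r)=\Theta(x,r)r^{n-2}.
\]
The pair $(x,r)$ is \emph{active} if $\Theta(x,r)=\theta(x,r)$. Since $\Theta(x,r)\ge\sqrt{\delta r}$, active pairs have $r\le\delta$.

The normalisations $w_{x,r}$ on comparable balls differ by almost orthogonal maps. Hence
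\begin{equation}\label{slow}
\begin{split}
&\Theta(x,s)\le(s/r)^{1/2}\Theta(x,r)\quad\text{for }s\ge r,\\
&\Theta(y,s)\lesssim\Theta(x,r)\quad\text{if }\sfd(x,y)\le Nr\text{ and }r/N\le s\le Nr .
\end{split}
\end{equation}
Along non-active scales $\Theta$ decays geometrically, so
\begin{equation}\label{geom}
\sum_{t\le s\le r}\Theta(x,s)\lesssim\Theta(x,r)+\sum_{t\le s\le r,\ (x,s)\text{ active}}\Theta(x,s).
\end{equation}

Let $\beta(x,r)$ be the infimum of the numbers $\beta$ such that $\Theta(x,r)\le\beta$, $\kappa r^2\le\beta\,\Theta(x,r)$, and $w_{x,r}/r$ is a $\beta$-chart on $(\X,\sfd/r)$. We always have $\beta(x,r)\lesssim\sqrt\delta$, and $\beta(y,s)\lesssim\beta(x,r)$ for $y\in B_{Nr}(x)$ and $s\le r$. At regular points, $\beta(x,r)\to0$ as $r\to0$.

When we work at a pair $(x,r)$, the symbol $o(1)$ denotes a quantity that tends to $0$ with $\beta(x,r)$. The rate depends only on $n$ and on the auxiliary parameters $\eta,\tau$ used below. In proofs we rescale to $r=1$ and write
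\[
B_t=B_t(x),\quad w=w_{x,r},\quad G=G(w)=I+k,\quad E=E(w),\quad e=e(w),\quad\Theta=m=\Theta(x,r).
\]
We are free to compose $w$ with an orthogonal map. In these units $\kappa=o(\Theta)$.

\begin{lem}\label{linear}
At every pair, in the units just described, the following hold.
\begin{itemize}
\item[i)] $e(B_N)+\|k\|_{L^p(B_N)}+\|\nabla k\|_{L^p(B_N)}\lesssim\Theta$, and $\int_{B_N}|k|^2=o(\Theta)$.
\item[ii)] $G>0$ a.e., and at every point near which $\nabla k$ is bounded. Moreover $\int_{B_N}|H|\lesssim\Theta$. If $\Phi$ is a fixed continuous function with $\Phi(I)=0$ and $|\Phi(G)|\lesssim|G^{-1}|^C$, then $\int_{B_N}|\Phi(G)||\nabla k|=o(\Theta)$.
\item[iii)] If $S=\sum_{t\le s\le1}\Theta(x,s)\le1$, then $|\fint_{B_t}G-I|\lesssim S$.
\item[iv)] If $q$ is harmonic on $B_{4L}$ and $\fint_{B_1}\nabla q\cdot\nabla w^a=0$ for all $a$, then
\[
e(q)(B_L)^{1/2}+\sup_{B_{2L}}|\nabla q|\lesssim D(q):=\int_{B_{4L}}|\hess q| .
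\]
\end{itemize}
\end{lem}
\begin{proof}
Let $a(x,r)=\fint_{B_r(x)}|G(w_{x,r})-I|$. For dyadic $\lambda\le1/4$ and $\delta$ small, Lemma \ref{green} gives
\[
a(x,\lambda r)\le C\lambda\,a(x,r)+C_\lambda\theta(x,r).
\]
Fix $\lambda$ with $C\lambda^{1/2}\le1/2$. Since $a\lesssim\delta$, induction and \eqref{slow} give $a\lesssim\Theta$ at all scales. Halving a radius changes $A$ by a factor $I+O(a)$, so iii) follows.

On $B_{8N}$ the quantities $a$ and $\theta$ are $\lesssim\Theta$. This follows from \eqref{slow} if $8Nr\le1$, and from the definition of a chart otherwise. Lemma \ref{green} now gives the first estimate in i), even on $B_{2N}$. The second follows because $k$ is bounded and $p>1$.

For ii), let $\mathcal M(y)=\sup_{s\le1}\fint_{B_s(y)}|\nabla k|$. The definition of a chart gives $\fint_{B_s(y)}G\ge cs^{C\delta}I$. The Poincar\'e inequality gives $|G(y)-\fint_{B_s(y)}G|\lesssim s\mathcal M(y)$. Choosing $s$ comparable to $c(1+\mathcal M(y))^{-2}$, we get
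\[
|G(y)^{-1}|\lesssim(1+\mathcal M(y))^{C\delta}.
\]
As $\mathcal M$ is bounded in $L^p$, the matrix $G^{-1}$ is bounded in any prescribed Lebesgue space when $\delta$ is small. Write $\partial_cf=\nabla f\cdot\nabla w^c$ and $H^{abc}=\hess w^a(\nabla w^b,\nabla w^c)$. Then
\begin{equation}\label{christ}
\partial_ck^{ab}=H^{abc}+H^{bac},\qquad2H^{abc}=\partial_ck^{ab}+\partial_bk^{ac}-\partial_ak^{bc}.
\end{equation}
Thus $|\hess w|\lesssim|H|\lesssim|G^{-1}|^{3/2}|\nabla k|$. H\"older's inequality gives ii), since $k$ is $o(1)$ in measure.

For iv), put $\alpha=\fint_{B_1}|\nabla q|$. The inequality $|\nabla|\nabla q||\le|\hess q|$ and the gradient estimate give $\sup_{B_{2L}}|\nabla q|\lesssim\alpha+D(q)$. The functions $\partial_aq$ have mean zero on $B_1$. So the Poincar\'e inequality gives $\alpha\lesssim D(q)+o(1)\sup_{B_{2L}}|\nabla q|$, and the last term can be absorbed. The bound on $e(q)$ follows by testing its definition with a cut-off.
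\end{proof}

Let $X_i=\Lambda_{ij}(G)\nabla w^j$ be the orthonormal frame obtained from $\nabla w^1,\dots,\nabla w^n$ by the Gram--Schmidt process. Its derivatives are defined a.e.\ by the chain rule. We put
\[
v=(w^1,\dots,w^{n-2}),\qquad J=\sqrt{\det G(v)},\qquad Z=-2\sum_i(\dive X_i)X_i .
\]
The frame is unchanged if $w$ is multiplied by a lower triangular matrix with positive diagonal. Normalising $G$ at a given point in this way, we see that $|Z|\lesssim|H|$.

\begin{lem}\label{lin2}
Let $\varphi$ be $1$-Lipschitz and supported in $B_{10}$. Let $Y$ be a vector field on $\RR^n$, supported in $\{|\cdot|\le L\}$, with $\|Y\|_{C^4}\lesssim1$. Then
\begin{gather}
-\int\nabla\varphi\cdot JZ=\int\varphi\dd e+o(\Theta),\label{flux}\\
\int(D_aY_b)(w)\dd E^{ab}-\frac12\int(\dive Y)(w)\dd e=o(\Theta).\label{bianchi}
\end{gather}
Here $D$ is the Euclidean derivative, and the functions of $w$ are taken to be zero outside $B_{2L}$.
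\end{lem}
\begin{proof}
Write $\simeq$ for equality up to an error that is $o(\Theta)$ in $L^1(B_N)$. We use Lemma \ref{linear} throughout. Since $\tr\hess w^a=0$, we have $\sum_bH^{abb}\simeq0$. Hence, by \eqref{christ},
\begin{equation}\label{gauge}
\partial_bk^{ab}\simeq\tfrac12\partial_a\tr k .
\end{equation}
The linearisation of $\Lambda$ at $I$ is $-k/2+S$, where $S$ is antisymmetric and linear in $k$. Therefore
\[
JZ\simeq(\partial_jk^{ij}-2\partial_jS_{ij})\nabla w^i\simeq\tfrac12\nabla\tr k-2\partial_jS_{ij}\nabla w^i .
\]
The first term gives the right-hand side of \eqref{flux}. For the second we have
\[
\int\partial_i\varphi\,\partial_jS_{ij}=-\int S_{ij}\hess w^i(\nabla w^j,\nabla\varphi)=o(\Theta).
\]
The equality holds for test functions $\varphi$ because $\hess\varphi$ is symmetric, and it extends to Lipschitz functions by approximation.

Next, $\Delta(f(w))=G^{ab}(D_{ab}f)(w)$ for smooth $f$. So
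\[
\int f(w)\dd E^{ab}=\frac12\int k^{ab}(\Delta_{\RR^n}f)(w)+o(\Theta).
\]
With $W=\Delta_{\RR^n}Y$, twice the left-hand side of \eqref{bianchi} is thus
\[
\int k^{ab}\partial_a(W_b(w))-\tfrac12\tr k\,\partial_b(W_b(w))+o(\Theta).
\]
Integrate by parts and use \eqref{gauge}.
\end{proof}

\subsection{Approximate scalar curvature}
The next identity is a form of the Gauss--Bonnet formula on the level sets of $v$. Its error involves the Hessian of $v$ only.

\begin{lem}\label{frame}
For Lipschitz $\psi$, a.e.\ on $\{|G(v)-I|\le1/2\}$ we have
\[
\sum_i\dive(\psi JX_i)\dive X_i-\tr\big(\nabla(\psi JX_i)\circ\nabla X_i\big)=-\nabla\psi\cdot JZ+O(|\psi||\hess v|^2).
\]
\end{lem}
\begin{proof}
Put $\gamma_{lij}=\nabla_{X_l}X_i\cdot X_j$, which is antisymmetric in $i,j$. Since $\sum_i\nabla_{X_i}X_i=Z/2$, the left-hand side equals $-\nabla(\psi J)\cdot Z+\psi JQ$, where
\[
Q=\sum_i(\dive X_i)^2-\sum_{i,j,l}\gamma_{lij}\gamma_{jil}.
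\]
Let $a$ range over $1,\dots,n-2$, and denote the last two indices by $\mathsf p,\mathsf q$. We have $\gamma_{laj}=O(|\hess v|)$. The remaining coefficients are $\alpha_l=\gamma_{l\mathsf{pq}}$.

Put $t_j=\sum_a\gamma_{aja}$. Then $\dive X_{\mathsf p}=\alpha_{\mathsf q}+t_{\mathsf p}$ and $\dive X_{\mathsf q}=-\alpha_{\mathsf p}+t_{\mathsf q}$. The terms of $Q$ that are quadratic in $\alpha$ cancel, and
\[
Q=2\alpha_{\mathsf q}t_{\mathsf p}-2\alpha_{\mathsf p}t_{\mathsf q}-2\sum_a\alpha_a(\gamma_{\mathsf{qp}a}-\gamma_{\mathsf{pq}a})+O(|\hess v|^2).
\]
The symmetry of $\hess v$ gives $\gamma_{\mathsf{qp}a}=\gamma_{\mathsf{pq}a}$. It also gives $X_j\cdot\nabla\log J=-t_j$ for $j=\mathsf p,\mathsf q$. Finally,
\[
Z=-2(\alpha_{\mathsf q}X_{\mathsf p}-\alpha_{\mathsf p}X_{\mathsf q})+O(|\hess v|),\qquad\nabla\log J=O(|\hess v|).
\]
Hence $Q=Z\cdot\nabla\log J+O(|\hess v|^2)$, and the claim follows.
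\end{proof}

Fix a dyadic $\sigma\le1$. Let $\xi_0,\xi_j$ be the partition associated with the active pairs $(y,t)$ such that $t\le\sigma$ and $y\in B_{4N}(\bar x)$. Write $w_j=w_{y_j,t_j}$ and $m_j=m(y_j,t_j)$. On $B_{3N}(\bar x)$ we define the non-negative measure
\[
\mu_\sigma=\xi_0\rho+\sum_{j\ge1}\xi_j\,e(w_j).
\]
In words, inside small active balls we replace the trace of $\Ric$ by the Bochner energy.

\begin{lem}\label{floor}
Let $y,x\in B_{2N+1}(\bar x)$ and $r\ge\sigma$.
\begin{itemize}
\item[i)] On $B_{20\sigma}(y)$ we have $\big|\mu_\sigma-e(w_{y,\sigma})+\xi_0|H|^2\mm\big|\le o(1)e(w_{y,\sigma})$, and $G(w_{y,\sigma})=I+o(1)$ where $\xi_0>0$. Moreover $m_j\lesssim\mu_\sigma(B_{t_j}(y_j))$.
\item[ii)] Work at $(x,r)$, rescaled to $r=1$. Let $\psi$ be supported in $B_{10}$, with $|\psi|\le1$ and $\mathrm{Lip}\,\psi\lesssim\sigma^{-1}$. Assume that $|\fint_{B_\sigma(z)}G(v)-I|\le\tau\le c$ whenever $\psi(z)\ne0$. Then
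\[
\Big|\int\psi\dd\mu_\sigma+\int\nabla\psi\cdot JZ\Big|\lesssim(\tau+o(1))\mu_\sigma(B_{20})+\int_{B_{10}}|\hess v|^2+\kappa .
\]
\end{itemize}
\end{lem}
\begin{proof}
If $\xi_0(z)>0$, then $z$ has no active scale $\le\sigma$. If $\xi_j(z)>0$, it has none in $(t_j,\sigma]$. By \eqref{geom} and Lemma \ref{linear} iii), the matrix $G(u)(z)$ in the first case, and $A(y_j,t_j)$ in the second, lies between $(1\pm o(1))A(z,\sigma)$. Together with \eqref{rho} this proves i). For the last claim in i), note that $\xi_0=0$ on $B_{t_j}(y_j)$.

For ii), we first treat $\psi\xi_j$, where $j\ge1$ and $\psi\xi_j\not\equiv0$. Up to a constant, $w=TOw_j$, with $O$ orthogonal and $T$ lower triangular with positive diagonal. So $w$ and $Ow_j$ have the same field $Z$. Their functions $J$ differ by the constant factor
\[
\Big(\det\fint_{B_{t_j}(y_j)}G(v)\Big)^{1/2}=1+O(\tau)+o(1).
\]
By \eqref{flux} at the pair $(y_j,t_j)$,
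\begin{equation}\label{piecej}
-\int\nabla(\psi\xi_j)\cdot JZ=\int\psi\xi_j\dd e(w_j)+O(\tau+o(1))m_j .
\end{equation}
Also $\int|\nabla(\psi\xi_j)||H|\lesssim m_j$. By i), the sum of these $m_j$ is $\lesssim\mu_\sigma(B_{20})<\infty$.

On $\{\psi\xi_0\ne0\}$ we have $G(v)=I+O(\tau)+o(1)$, and $G\ge2c_\sigma I$ for some $c_\sigma>0$. Modify $\Lambda$ and $J$ to smooth functions of $G$, leaving them unchanged on $\{G>c_\sigma I\}$. Cut off the resulting fields $X_i$ outside $B_{11}$; they are then bounded and belong to $H^{1,2}_H(T\X)$. Apply \eqref{yano} to each $X_i$ with the function $J\psi_l$, where $\psi_l=\psi(1-\sum_{1\le j\le l}\xi_j)$, and sum over $i$.

On the right-hand side, the coefficient of $\psi_l$ is integrable and that of $\nabla\psi_l$ is bounded by a multiple of $|H|$. As $l\to\infty$, $\psi_l\to\psi\xi_0$ everywhere, and $\nabla\psi_l$ converges in $L^1(|H|\mm)$. Call the limit $\nabla(\psi\xi_0)$. It vanishes a.e.\ on $\{\psi\xi_0=0\}$, because $\sum t_j^n<\infty$ and so a.e.\ point lies in finitely many balls $B_{5t_j}(y_j)$. Thus the modification is not seen in the limit. Theorem \ref{bg} and Lemma \ref{frame} give
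\[
\int\psi\xi_0J\dd\tr\Ric=-\int\nabla(\psi\xi_0)\cdot JZ+O\Big(\int_{B_{10}}|\hess v|^2\Big).
\]
Here $J=1+O(\tau)+o(1)$ on $\{\psi\xi_0\neq0\}$. Adding \eqref{piecej} over $j$ proves ii).
\end{proof}

\subsection{Active balls and necks}
We now write $\mu=\mu_\sigma$ and only consider radii $\ge\sigma$. No constant will depend on $\sigma$. Let $\mathcal T(x,r)$ be the set of $r^{-1}$-Lipschitz functions supported in $B_{10r}(x)$ and bounded by $1$. We shall prove by induction on $r$ that
\begin{equation}\tag{S}\label{S}
\Big|\int\varphi\dd\big(\mu-e(w_{x,r})\big)\Big|\le\eps_0\,m(x,r)\qquad\text{for every }\varphi\in\mathcal T(x,r).
\end{equation}
Here $\eps_0=\eps_0(n)$ is small, and the other constants do not depend on it. Property \eqref{S} implies
\begin{equation}\label{mass}
\mu(B_{9r}(x))\lesssim m(x,r),\qquad\mu(B_{2r}(x))\ge m(x,r)/2\quad\text{if $(x,r)$ is active}.
\end{equation}

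Let $\mathcal V(y,t)=\mm(B_t(y))/(\omega_nt^n)$. We define the \emph{pinching}
\[
P(y,s)=\mathcal V(y,32Ls)-\mathcal V(y,64Ls)+C\kappa s^2 .
\]
By the Bishop--Gromov inequality we can choose $C$ so that $P(y,s)\ge\kappa s^2$. The sum over scales telescopes, so
\begin{equation}\label{tele}
\sum_{s\le r}P(y,s)=o(1)\qquad\text{for }y\in B_{Nr}(x).
\end{equation}
An active pair $(x,r)$ is an \emph{$\eta$-neck} if $\tr(E(w_{x,r})|_V)(B_{Lr}(x))\le\eta\,m(x,r)$ for some subspace $V\subset\RR^n$ of dimension $n-2$.

\begin{lem}\label{active}
Let $(x,r)$ be active and satisfy \eqref{S}. Put $\Pi=\int_{B_{5r}(x)}P(y,r)\dd\mu(y)$.
\begin{itemize}
\item[i)] If $(x,r)$ is not an $\eta$-neck, and $\beta(x,r)$ is small depending on $\eta$, then
\[
\eta\,\Theta(x,r)m(x,r)\lesssim\Pi .
\]
\item[ii)] If $f$ is a linear combination of the components of $u$, and $|\nabla f|\lesssim1$ on $B_{4Lr}(x)$, then
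\[
\Theta(x,r)\,e(f)(B_r(x))\lesssim\Pi+r^n\Big(\fint_{B_{4Lr}(x)}|\hess f|\Big)^2 .
\]
\end{itemize}
\end{lem}
\begin{proof}
Rescale to $r=1$, so that $e(B_1)=\Theta$. Put $\bar P=\Pi/\Theta$. By \eqref{mass}, $\bar P\gtrsim\kappa$. Fix a smooth radial function $0\le\phi\le1$ on $\RR^n$ that equals $1$ on $\{|\cdot|\le2\}$ and vanishes outside $\{|\cdot|\le3\}$.

\step1 \emph{The measure $\mu$ is spread in $n-2$ directions.} Let $W\subset\RR^n$ be an affine subspace of dimension $n-3$ through a point $b$ with $|b|\le6$. Let $\pi$ be the orthogonal projection onto its normal space. Apply \eqref{bianchi} to $Y=\phi\,\pi(\cdot-b)$. Since $\frac32e-\tr(\pi E)\ge\frac12e$, we obtain
\[
\Theta\lesssim\int_{B_4}\mathrm{dist}(w,W)\dd e .
\]
By \eqref{S} with $\eps_0$ small, $\Theta\lesssim\int_{B_5}\mathrm{dist}(w,W)\dd\mu$. As $\mu(B_5)\lesssim\Theta$, it follows that
\[
\mu\{y\in B_5:\mathrm{dist}(w(y),W)\ge c\}\ge c\Theta .
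\]
Using Chebyshev's inequality, we can therefore choose in turn $y_0,\dots,y_{n-2}\in B_5$ with $P(y_a,1)\lesssim\bar P$, such that each $w(y_a)$, $a\geq1$, is at distance at least $c$ from the affine span of the preceding ones.

\step2 \emph{The energy is not of rank one.} We claim that for every unit vector $\mathsf n\in\RR^n$, the measure $e'=\tr(E|_{\mathsf n^\perp})$ satisfies
\begin{equation}\label{gap}
e'(B_L)\ge c\Theta .
\end{equation}
Let $l=L/4$. The radial function $g=\phi-l^{-n}\phi(\cdot/l)$ has integral zero. So it is the divergence of a radial field $Y_0$ supported in $\{|\cdot|\le3l\}$. Put $Y=Y_0-2(Y_0\cdot\mathsf n)\mathsf n$. Then
\[
\mathsf n\cdot D_{\mathsf n}Y-\tfrac12\dive Y=-\tfrac12g .
\]
As $E\ge0$, the total variation of $E-e\,\mathsf n\otimes\mathsf n$ on $B_L$ is $\lesssim(\Theta e'(B_L))^{1/2}$. Thus \eqref{bianchi} gives
\[
\Theta\le\int\phi(w)\dd e\le l^{-n}e(B_L)+C(\Theta e'(B_L))^{1/2}+o(\Theta).
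\]
An active pair has radius at most $\delta$, so \eqref{slow} gives $e(B_L)\le2L^{n-3/2}\Theta$. With $L=4^{n+1}$, the first term on the right is at most $\Theta/2$. This proves \eqref{gap}.

\step3 \emph{Sharp splitting} (compare \cite[Section 6]{CJN}). Let $y$ be one of the points $y_a$, and let $d=\sfd(y,\cdot)$. By Laplacian comparison, $\nu=(2n+C\kappa)\mm-\Delta d^2$ is non-negative on $B_{64L}(y)$. For a.e.\ $t$,
\[
\nu(B_t(y))=C\kappa\,\mm(B_t(y))-2\omega_nt^{n+1}\partial_t\mathcal V(y,t).
\]
Integrating over $t\in[32L,64L]$ gives $\nu(B_{32L}(y))\lesssim P(y,1)$.

Solve $\Delta F=2n$ with $F-d^2\in H^{1,2}_0(B_{32L}(y))$. By Lemma \ref{green}, $F-d^2$ has $W^{1,1}$ norm $\lesssim P(y,1)$ on $B_{16L}(y)$. On $B_{12L}(y)$ we also have $|\nabla F|\lesssim1$. Hence $F-d^2=o(1)$ uniformly there, and $|\nabla F|^2-4F$ has $L^1$ norm $\lesssim P(y,1)$ there. Test the identity
\[
\tfrac12\Delta(|\nabla F|^2-4F)=\Ric(\nabla F,\nabla F)+|\hess F-2\mathrm g|^2\mm
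\]
with a cut-off. It shows that $\Ric(\nabla F,\nabla F)+(2\kappa|\nabla F|^2+|\hess F-2\mathrm g|^2)\mm$ has mass $\lesssim\bar P$ on $B_{8L}(y)$.

Let $F_a$ be the function obtained from $y_a$. The differences $F_a-F_0$ are harmonic. Up to constants, they are uniformly $o(1)$-close to $2(w(y_0)-w(y_a))\cdot w$. Take linear combinations, with coefficients bounded by Step 1, and rotate $w$. We obtain harmonic functions $z^1,\dots,z^{n-2}$ with
\begin{equation}\label{sharp}
\sup_{B_{4L}}|\nabla(z^a-w^a)|=o(1),\qquad e(z^a)(B_{4L})\lesssim\bar P .
\end{equation}

\step4 \emph{Proof of i).} Let $f$ be harmonic with $|\nabla f|\lesssim1$ on $B_{4L}$. By \eqref{sharp} we can write uniquely
\[
f=b\cdot z+\ell\cdot w+q,
\]
where $b\in\RR^{n-2}$, $\ell\in\{0\}\times\RR^2$, and $q$ has $\fint_{B_1}\nabla q\cdot\nabla w^a=0$ for all $a$. Moreover $|b|+|\ell|\lesssim1$. By Lemma \ref{linear} ii) and iv),
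\begin{equation}\label{rest}
e(q)(B_L)^{1/2}+\sup_{B_{2L}}|\nabla q|\lesssim D(f)+\bar P^{1/2}+\Theta|\ell| .
\end{equation}
For $f=w^a$ with $a\le n-2$, we have $D(f)\lesssim\Theta$ and $\ell=o(1)$. So $e(w^a-\ell\cdot w)(B_L)\lesssim\bar P+\Theta^2$. This gives a subspace $V$, $o(1)$-close to $\RR^{n-2}\times\{0\}$, with
\begin{equation}\label{Vsmall}
\tr(E|_V)(B_L)\lesssim\bar P+\Theta^2 .
\end{equation}
Since $\Theta=o(1)$, assertion i) follows.

\step5 \emph{Proof of ii).} We always have $e(f)(B_1)\lesssim\Theta$. So we may assume that $\bar P\le c_1\Theta$, with $c_1=c_1(n)$ small. Decompose $f$ as in Step 4.

Let $\mathcal K(\cdot,\cdot)=\int\chi\dd E(\cdot,\cdot)$, where $\chi$ is a cut-off equal to $1$ on $B_L$ and supported in $B_{2L}$. By \eqref{gap}, applied to the hyperplane $V+\RR\ell$, and by \eqref{Vsmall},
\[
\Theta|\ell|^2\lesssim\mathcal K(\ell\cdot w,\ell\cdot w)=\mathcal K(f,\ell\cdot w)-\mathcal K(b\cdot z,\ell\cdot w)-\mathcal K(q,\ell\cdot w).
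\]
By \eqref{holonomy}, the first term on the right is $\lesssim(D(f)+\kappa)|\ell|$. By the Cauchy--Schwarz inequality, the second is $\lesssim(\bar P\Theta)^{1/2}|\ell|$. For the third, use \eqref{holonomy} with the Hessian falling on $\ell\cdot w$; it is $\lesssim\Theta|\ell|\sup_{B_{2L}}|\nabla q|$.

Use \eqref{rest}, together with $\kappa\lesssim(\bar P\Theta)^{1/2}$ and $\Theta=o(1)$. We conclude that
\[
\Theta|\ell|\lesssim D(f)+(\bar P\Theta)^{1/2}.
\]
Therefore $e(f)(B_1)\lesssim\bar P+\Theta|\ell|^2+e(q)(B_1)\lesssim\bar P+D(f)^2/\Theta$, which is ii).
\end{proof}

\begin{lem}\label{neck}
Let $(x,r)$ be an $\eta$-neck, with $\eta\le c$. Assume \eqref{S} for all $(y,s)$ with $y\in B_{20r}(x)$ and $\sigma\le s\le r$. Then for every $\varphi\in\mathcal T(x,r)$,
\[
\Big|\int\varphi\dd\big(\mu-e(w_{x,r})\big)\Big|\lesssim(\sqrt\eta+o(1))\,m(x,r).
\]
\end{lem}
\begin{proof}
Rescale to $r=1$, and rotate $w$ so that $e(v)(B_L)\le\eta\Theta$. By \eqref{mass} and a covering, $\mu(B_{20})\lesssim\Theta$. Put $s_0=1/(4L)$ and
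\[
U(y)=\sum_{\sigma\le s\le s_0}s^{2-n}e(v)(B_s(y)).
\]
Apply Lemma \ref{green} to $G(v)-I$ on $B_L$, and average the pointwise bound over $B_\sigma(y)$. This gives
\begin{equation}\label{Ucontrols}
\Big|\fint_{B_\sigma(y)}G(v)-I\Big|\lesssim U(y)+o(1)\qquad\text{for }y\in B_{10}.
\end{equation}

\step1 \emph{A Carleson estimate.} For each $s\in[\sigma,s_0]$, choose a maximal $s$-separated set $\{z_{s,i}\}_i$ among the points $z\in B_{12}$ such that $(z,s)$ is active.

Let $y\in B_{12}$ and $s\le t\le s_0$. If $z_{s,i}\in B_t(y)$, then \eqref{mass} and \eqref{slow} give
\[
\mu(B_{2s}(z_{s,i}))\gtrsim(s/t)^{1/2}\Theta(y,t)s^{n-2}.
\]
On the other hand, $\mu(B_{3t}(y))\lesssim\Theta(y,t)t^{n-2}$. So there are $\lesssim(t/s)^{n-3/2}$ such points, and
\[
\sum_{s\le t}\ \sum_{z_{s,i}\in B_t(y)}s^n\lesssim t^n .
\]
This packing condition implies that for every $g\ge0$,
\begin{equation}\label{carleson}
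\sum_{s,i}s^n\Big(\fint_{B_{4Ls}(z_{s,i})}g\Big)^2\lesssim\int_{B_{13}}g^2 .
\end{equation}
Indeed, consider the balls on which the average exceeds a level $\lambda$. By Vitali's lemma and the packing condition, the sum of their $s^n$ is $\lesssim\mm\{\mathcal M(g\chi_{B_{13}})>\lambda\}$, where $\mathcal M$ is the uncentred maximal operator. Integrate against $\lambda\dd\lambda$.

\step2 \emph{$U$ is small on most of $\mu$.} We use Fubini's theorem and \eqref{mass}, then \eqref{geom}, and then Lemma \ref{active} ii) for the components of $v$:
\begin{align*}
\int_{B_{11}}U\dd\mu&\lesssim\int_{B_{12}}\sum_s\Theta(z,s)\dd e(v)(z)\\
&\lesssim\Theta\,e(v)(B_{12})+\sum_{s,i}\Theta(z_{s,i},s)\,e(v)(B_s(z_{s,i}))\\
&\lesssim o(\Theta)+\int_{B_{13}}\sum_sP(y,s)\dd\mu(y)+\sum_{s,i}s^n\Big(\fint_{B_{4Ls}(z_{s,i})}|\hess v|\Big)^2 .
\end{align*}
By \eqref{tele} and \eqref{carleson}, it follows that
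\begin{equation}\label{Usmall}
\int_{B_{11}}U\dd\mu\lesssim(\eta+o(1))\Theta .
\end{equation}

\step3 \emph{Removing the set where $U$ is large.} Let $\tau=\sqrt\eta$, and let $y\in B_{10}$ satisfy $U(y)>\tau$. The term of $U(y)$ at scale $s$ is $\lesssim\Theta(y,s)$. So any run of consecutive non-active scales contributes only $o(1)$. Hence there is an active $(y,t)$, with $\sigma\le t\le s_0$, such that the terms with $s\ge t$ add up to at least $\tau/2$. For $y'\in B_{2t}(y)$ and $s\ge t$ we have $B_s(y)\subseteq B_{4s}(y')$. Thus $U\ge c\tau$ on $B_{2t}(y)$.

Let $\chi_0,\chi_j$ be the partition associated with these pairs, and let $(y'_j,t'_j)$ be the selected ones. By \eqref{mass}, disjointness and \eqref{Usmall},
\[
M:=\sum_jm(y'_j,t'_j)\lesssim\tau^{-1}\int_{B_{11}}U\dd\mu\lesssim(\sqrt\eta+o(1))\Theta .
\]
By \eqref{Ucontrols}, Lemma \ref{floor} ii) applies to $\psi=\varphi\chi_0$. It gives
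\[
\Big|\int\psi\dd\mu+\int\nabla\psi\cdot JZ\Big|\lesssim(\sqrt\eta+o(1))\Theta .
\]
Replacing $\psi$ by $\varphi$ changes the first integral by $O(M)$, by \eqref{mass}. It changes the second by
\[
O\Big(\sum_j\frac1{t'_j}\int_{B_{5t'_j}(y'_j)}|H|\Big)=O(M),
\]
by Lemma \ref{linear} ii). We conclude with \eqref{flux}.
\end{proof}

\subsection{Comparison with the Bochner energy}
For a constant array $h=(h^{abc})$, symmetric in $b,c$, put $\ell_h(w)^{ab}=(h^{abc}+h^{bac})w^c$. The array $h$ will stand for the value of the Hessian at the centre of the ball.

\begin{prop}\label{main}
For every $\eps>0$ there are $\beta_\eps,C_\eps>0$ with the following property. Let $r\ge\sigma$, and assume \eqref{S} for all $(y,s)$ with $y\in B_{30r}(x)$ and $\sigma\le s\le r/2$. Assume also that $\beta(x,r)\le\beta_\eps$ and $r^2|h|^2\le\beta_\eps\Theta(x,r)$. Then, with $w=w_{x,r}$ and $B=B_{20r}(x)$, every $\varphi\in\mathcal T(x,r)$ satisfies
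\begin{equation}\label{star}
\begin{split}
\Big|\int\varphi\dd\big(\mu-e(w)+|h|^2\mm\big)\Big|&\le\eps\big(\mu+e(w)+|h|^2\mm\big)(B)\\
&\quad+\frac{C_\eps}{r^2}\int_B|G(w)-I-\ell_h(w)|^2 .
\end{split}
\end{equation}
\end{prop}
\begin{proof}
Rescale to $r=1$. Let $s_0=1/(4L)$, and let $\tau$ be small.

\step1 \emph{Stopping time.} For $y\in B_{10}$, stop at the largest $t\in[\sigma,s_0]$, if there is one, such that $(y,t)$ is active and
\[
\text{either $(y,t)$ is a $\tau$-neck,}\qquad\text{or}\quad\sum_{t\le s\le s_0}\Theta(y,s)\ge\tau .
\]
By \eqref{geom}, the sum of the $\Theta(y,s)$ down to the stopping scale is at most $\tau+o(1)$. If $y$ does not stop, the same holds down to scale $\sigma$. By Lemma \ref{linear} iii),
\begin{equation}\label{close}
\fint_{B_t(y)}G=I+O(\tau),
\end{equation}
where $t$ is the stopping scale, or $t=\sigma$ if $y$ does not stop.

Let $\chi_0,\chi_j$ be the partition associated with the stopping pairs. Denote the selected pairs by $(y'_j,t'_j)$, and put $m'_j=m(y'_j,t'_j)$. By \eqref{mass}, $\sum m'_j\lesssim\mu(B)$.

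\step2 \emph{Most stopping pairs are necks.} For each $s\in[\sigma,s_0]$, take a maximal $s$-separated set $\{z_{s,i}\}_i$ among the $z\in B_{10}$ such that $(z,s)$ is active and not a $\tau$-neck. Let $\mathcal N$ be the sum over $s,i$ of $\Theta(z_{s,i},s)$ times the indicator function of $B_{3s}(z_{s,i})$. By \eqref{mass}, Lemma \ref{active} i) and \eqref{tele},
\[
\int\mathcal N\dd\mu\lesssim\tau^{-1}\int_B\sum_sP(y,s)\dd\mu(y)=o(1)\mu(B).
\]
Suppose that $(y'_j,t'_j)$ is not a $\tau$-neck. Then no active $(y'_j,s)$ with $t'_j\le s\le s_0$ is one. By \eqref{geom} and \eqref{slow}, $\mathcal N\ge c\tau$ on $B_{2t'_j}(y'_j)$. So the sum of the corresponding $m'_j$ is $o(1)\mu(B)$.

A fixed multiple of $\varphi\chi_j$ belongs to $\mathcal T(y'_j,t'_j)$. By \eqref{close}, $e(w_{y'_j,t'_j})=(1+O(\tau))e$. Use Lemma \ref{neck} on the necks, and \eqref{mass} on the other selected pairs. We obtain
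\begin{equation}\label{stopped}
\Big|\int\varphi(1-\chi_0)\dd(\mu-e)\Big|\lesssim(\sqrt\tau+o(1))\mu(B).
\end{equation}

\step3 \emph{The remaining region.} Points of $B_{10}$ with $\chi_0>0$ do not stop. Put $\zeta=\chi_0\xi_0$. By \eqref{close} and Lemma \ref{floor} i), we have $|k|\lesssim\tau$ on $\{\zeta>0\}\cap B_{10}$, and
\begin{equation}\label{unstopped}
\Big|\int\varphi\chi_0\dd(\mu-e)+\int\varphi\zeta|H|^2\Big|\lesssim\tau e(B).
\end{equation}

Let $g=k-\ell_h(w)$. If $\beta_\eps$ is small, then $|g|\le C\tau$ on $\{\zeta>0\}\cap B_{10}$. Moreover $|\Delta g|=|\Delta k|\lesssim e$. Let $\Phi$ be the even convex function with $\Phi(0)=0$ whose derivative is the truncation of the identity at level $C\tau$. Let $\chi$ be a cut-off with bounded Laplacian, equal to $1$ on $B_{10}$ and supported in $B$. For each entry of $g$,
\[
\int\chi\Phi''(g)|\nabla g|^2=\int\Phi(g)\Delta\chi-\int\chi\Phi'(g)\dd\Delta g\lesssim\int_B|g|^2+\tau e(B).
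\]
On $\{\zeta>0\}\cap B_{10}$, formula \eqref{christ} gives $|H^{abc}-h^{abc}|\lesssim|\nabla g|+\tau|h|$. Hence
\[
\big||H|^2-|h|^2\big|\lesssim\sqrt\tau|h|^2+\tau^{-1/2}|\nabla g|^2
\]
there, and so
\begin{equation}\label{hessian}
\int_{B_{10}}\zeta\big||H|^2-|h|^2\big|\lesssim\sqrt\tau\big(e+|h|^2\mm\big)(B)+\tau^{-1/2}\int_B|g|^2 .
\end{equation}

Finally, $\{\zeta\ne1\}\cap B_{10}$ is covered by balls $B_{5t}(y)$ coming from the two partitions. The numbers $m(y,t)$ of these balls add up to $O(\mu(B))$. Each has $t^n\lesssim m(y,t)/\Theta$, by \eqref{slow}. Thus
\[
|h|^2\mm(\{\zeta\ne1\}\cap B_{10})\lesssim\beta_\eps\mu(B).
\]
Combine this with \eqref{stopped}, \eqref{unstopped} and \eqref{hessian}. Then choose first $\tau$ and then $\beta_\eps$ small.
\end{proof}

\begin{prop}\label{induction}
If $\delta=\delta(n)$ is small enough, then \eqref{S} holds for all pairs with $r\ge\sigma$ and $\sfd(x,\bar x)\le N(2-r)$. In particular, the first assumption of Proposition \ref{main} holds for all such pairs.
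\end{prop}
\begin{proof}
If $(x,r)$ is such a pair, then so is every $(y,s)$ with $y\in B_{30r}(x)$ and $\sigma\le s\le r/2$. We argue by induction on $r$, starting from $r=\sigma$.

We have $\mu(B_{20r}(x))\lesssim m(x,r)$. For $r=\sigma$ this follows from Lemma \ref{floor} i). For $r>\sigma$ it follows from the inductive hypothesis and a covering by balls of radius $r/2$.

Apply Proposition \ref{main} with $h=0$. By Lemma \ref{linear} i), the right-hand side of \eqref{star} is at most $(C\eps+C_\eps o(1))m(x,r)$. Choose first $\eps$ and then $\delta$ so that this is at most $\eps_0m(x,r)$.
\end{proof}

\subsection{Scalar curvature measure}\label{conclusion}
We fix $\delta$ as in Proposition \ref{induction}, and put $\varphi_{x,r}=\min\{1,(2-\sfd(x,\cdot)/r)^+\}$.

\begin{defn}
A finite measure $\mu\ge0$ on $B_9(\bar x)$ is \emph{subordinate} to the $\delta$-chart $u$ if the following two conditions hold.
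\begin{itemize}
\item[a)] For every pair $(x,r)$ with $x\in B_1(\bar x)$, we have $|\int\varphi_{x,r}\dd(\mu-e(w_{x,r}))|\le C\eps_0m(x,r)$.
\item[b)] For every regular $x\in B_1(\bar x)$, every $h$ and every $\eps>0$, inequality \eqref{star} holds for all small dyadic $r$, with $\varphi=\varphi_{x,r}$ and $B=B_{22r}(x)$.
\end{itemize}
\end{defn}

\begin{lem}\label{limit}
Let $(\X_i,\bar x_i)\to(\X,\bar x)$, and let $u_i$ be $\delta$-charts with $u_i(\bar x_i)=0$ and $A(\bar x_i,1)=I$. Let $\sigma_i\to0$, and let $\mu_i$ be the measure $\mu_{\sigma_i}$ built from $u_i$. Along a subsequence, $u_i$ converges to a $\delta$-chart $u$, and $\mu_i$ converges weakly in $B_9(\bar x)$ to a measure subordinate to $u$.
\end{lem}
\begin{proof}
The masses are bounded by \eqref{mass}, and the $u_i$ are locally equi-Lipschitz. Along a subsequence $u_i\to u$, and $G(u_i)\to G(u)$ strongly in $L^2_{\rm loc}$. Hence $E(u_i)\rightharpoonup E(u)$, by the second formula for $E$. The conditions defining a chart pass to the limit.

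For $x_i\to x$ and fixed $r$, the numbers $\Theta(x_i,r)$ are eventually comparable with $\Theta(x,r)$, with dimensional constants. So \eqref{S} gives a). Now let $x$ be regular. By the discussion after Proposition \ref{transf}, $\beta(x_i,r)\le\beta_\eps$ for small $r$ and $i\ge i(r)$. Also $r^2|h|^2\le\beta_\eps\sqrt{\delta r}\le\beta_\eps\Theta(x_i,r)$ for small $r$. Thus Proposition \ref{main} gives b).
\end{proof}

Taking a constant sequence, we see that subordinate measures exist. By a), they satisfy $\mu(B_r(x))\lesssim r^{n-2}$ for $x\in B_1(\bar x)$ and $r\le1$.

\begin{prop}\label{unique}
Let $\mu$ be subordinate to $u$, and let $\mathcal Z=\{\det G(u)=0\}\cap B_1(\bar x)$.
\begin{itemize}
\item[i)] $\mathcal Z$ has zero capacity.
\item[ii)] $\mu=\tr\Ric+2n\kappa\mm$ on $(\Reg(\X)\cap B_1(\bar x))\setminus\mathcal Z$.
\item[iii)] On $\Reg(\X)$, the measure $\mu-2n\kappa\mm$ does not depend on the choices made. More precisely, let $\mu'$ be subordinate to another $\delta$-chart $u'$, possibly at another dyadic scale and for another constant $\kappa'$. Then $\mu-2n\kappa\mm=\mu'-2n\kappa'\mm$ on the regular points common to the two unit balls.
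\end{itemize}
\end{prop}
\begin{proof}
\step1 Let $x\in\mathcal Z$. By Lemma \ref{linear} iii) and \eqref{geom}, the sum of $\theta(x,r)$ over the active scales diverges. At those scales, a) gives $\theta(x,r)\lesssim r^{2-n}\mu(B_{2r}(x))$. So the Green potential $f$ of $\mu\mres B_3(\bar x)$ in $B_4(\bar x)$ is infinite on $\mathcal Z$. The function $\min\{f,t\}/t$ equals $1$ on the open set $\{f>t\}$, and its energy is at most $\mu(B_3(\bar x))/t$. Letting $t\to\infty$ proves i).

\step2 Let $\lambda=\mu+e(u)+\mm$, and let $x\in B_1(\bar x)\setminus\mathcal Z$ be regular. Since $\lambda(B_r(x))\gtrsim r^n$, there are dyadic radii $r\to0$ with $\lambda(B_{128r}(x))\le C\lambda(B_r(x))$. We work along these radii. As $A(x,r)\to G(u)(x)>0$, we have
\[
e(w_{x,r})=(1+o(1))\tr\big(G(u)(x)^{-1}E(u)\big).
\]
By b) and \eqref{diff}, for $\lambda$-a.e.\ such $x$ the measure $\mu-\tr(G(u)^{-1}E(u))+|h|^2\mm$ has $\lambda$-density zero at $x$, provided that $h$ satisfies
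\begin{equation}\label{taylor}
r^{-2}\int_{B_{22r}(x)}|G(w_{x,r})-I-\ell_h(w_{x,r})|^2=o\big(\lambda(B_r(x))\big).
\end{equation}

At almost every point of the part of $\lambda$ that is singular with respect to $\mm$, take $h=0$. The measure $|\hess u|^2\mm$ has $\lambda$-density zero at such points. So \eqref{taylor} follows from the Poincar\'e inequality and \eqref{diff}.

At $\mm$-a.e.\ point, let $h^{abc}$ be the Lebesgue value of $H^{abc}$ for the map $G(u)(x)^{-1/2}u$. Then $|h|=|H|(x)$. We may assume that $x$ is a Lebesgue point of $G(u)$, of $|\hess u|^2$, and of the $H^{abc}$ in the $L^2$ sense. By \eqref{christ}, the mean square of $\nabla(G(w_{x,r})-\ell_h(w_{x,r}))$ on $B_{22r}(x)$ tends to zero. The mean of $G(w_{x,r})-I$ on $B_r(x)$ is zero. The mean of $w_{x,r}$ is $o(r)$, because its blow-ups are linear. Again the Poincar\'e inequality gives \eqref{taylor}.

In view of \eqref{rho}, this proves ii).

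\step3 By i) and ii), it remains to show that $\mu=\mu'$ on the regular points of $\mathcal Z\cup\mathcal Z'$, which form an $\mm$-null set. Let $x$ be such a point, and put $\hat\theta(r)=\theta(x,r)+\theta'(x,r)$. By Step 1, $\sum_r\hat\theta(r)=\infty$, so $r^{-1/2}\hat\theta(r)$ is unbounded. Choose radii $r\to0$ at which it exceeds all its values at larger radii. At these radii,
\[
\Theta(x,r)+\Theta'(x,r)\lesssim\hat\theta(r).
\]
Put $\hat m=\hat\theta(r)r^{n-2}$ and $\lambda=\mu+\mu'$. By a), with $\eps_0$ small, and by \eqref{slow},
\begin{equation}\label{doubling}
\lambda(B_{128r}(x))\lesssim\hat m\lesssim\int\varphi_{x,r}\dd\lambda .
\end{equation}
Write $w=w_{x,r}$ and $w'=w'_{x,r}$. By b) with $h=0$ and Lemma \ref{linear} i),
\[
\int\varphi_{x,r}\dd(\mu-e(w))=o(\hat m),\qquad\int\varphi_{x,r}\dd(\mu'-e(w'))=o(\hat m).
\]
Changing $\kappa$ changes these energies by $O(r^n)=o(\hat m)$, so we may compute both with the same $\kappa$.

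By Lemma \ref{linear} ii) and iv), we can write $w'=Tw+q$ with
\[
\sup_{B_{2r}(x)}|\nabla q|\lesssim\hat\theta,\qquad e(q)(B_{2r}(x))\lesssim\hat\theta\,\hat m .
\]
Both $G(w)$ and $G(w')$ have mean $I$ on $B_r(x)$, so $TT^t=I+o(1)$. Since $\hat\theta(r)\to0$, the Cauchy--Schwarz inequality gives $\int\varphi_{x,r}\dd(e(w')-e(w))=o(\hat m)$. Therefore
\[
\int\varphi_{x,r}\dd(\mu-\mu')=o(\hat m).
\]
By \eqref{doubling} and \eqref{diff}, the density of $\mu-\mu'$ with respect to $\lambda$ vanishes at $\lambda$-a.e.\ such $x$. This proves iii).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{transf}, every regular point is the centre of a $\delta$-chart at some small dyadic scale. On the corresponding unit ball we define
\[
\Scal_\X=(\mu-2n\kappa\mm)\mres\Reg(\X),
\]
where $\mu$ is any subordinate measure, scaled back to the original metric. By Proposition \ref{unique} iii), these local definitions agree and do not depend on any choice.

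Neither $|\Ric|$ nor $\mm$ charges sets of zero capacity. So parts i) and ii) of Proposition \ref{unique} give the decomposition in i), with $\mathbf S=\mu\mres(\mathcal Z\cap\Reg(\X))$. In a smooth region $\mathcal Z$ is empty, by Lemma \ref{linear} ii), and there $\tr\Ric=R\,\vol$.

For ii), let $\bar x\in\Reg(\X)$ and $\bar x_i\to\bar x$. After a dyadic rescaling, Proposition \ref{transf} provides $\delta$-charts $u_i$ centred at $\bar x_i$ for all large $i$. We normalise them as in Lemma \ref{limit}. Let $U$ be the union, over all $\bar x$, of the corresponding unit balls.

Let $\mu^i$ be a weak limit, as $\sigma\to0$, of the measures $\mu_\sigma$ on $\X_i$. On $B_1(\bar x_i)$ we have
\[
0\le\Scal_{\X_i}+2n\kappa\mm_i=\mu^i\mres\Reg(\X_i)\le\mu^i,
\]
and the masses of the $\mu^i$ are uniformly bounded. The last inequality is an equality if the singular set of $\X_i$ is $\HH^{n-2}$-null, because $\mu^i(B_r)\lesssim r^{n-2}$.

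By a diagonal argument and Lemma \ref{limit}, every subsequence has a further subsequence along which $\mu^i$ converges to a measure subordinate to a chart on $\X$. Since $\mm_i\rightharpoonup\mm$, assertion ii) follows from the definition of $\Scal_\X$.
\end{proof}

\begin{proof}[Proof of the Corollary]
All points of $M$ are regular, so $U=M$. By the Main Theorem, every subsequential limit of $R_i\,\vol_i$ equals $R\,\vol$. For the last claim, use $|\mathrm{Ric}_i-Kg_i|\le R_i-nK$ together with volume convergence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} A.~D. Aleksandrov, V.~A. Zalgaller, \emph{Intrinsic geometry of surfaces}, Amer. Math. Soc., 1967.
\bibitem{AH} L. Ambrosio, S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem{Ba} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).
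\bibitem{BG} C. Brena, N. Gigli, \emph{Fine representation of Hessian of convex functions and Ricci tensor on RCD spaces}, arXiv:2310.07536.
\bibitem{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).
\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{DS} G. David, S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.
\bibitem{DPG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{FHS} M. Flaim, E. Hupp, K.-T. Sturm, \emph{Gaussian volume functional, integral scalar curvature, and minimal super-Ricci flows}, arXiv:2603.18942.
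\bibitem{Gi} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{Gr} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).
\bibitem{Han} B.-X. Han, \emph{Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).
\bibitem{HZ} T. Hao, J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem{Ho} S. Honda, \emph{Spectral convergence under bounded Ricci curvature}, arXiv:1510.05349.
\bibitem{JL} W. Jiang, G. Liu, \emph{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.
\bibitem{LP} N. Lebedeva, A. Petrunin, \emph{Curvature tensor of smoothable Alexandrov spaces}, Geom. Topol. 28 (2024).
\bibitem{Na} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020), 104.
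\bibitem{OAI} OpenAI, \emph{Gigli's distributional curvature characterization of Alexandrov spaces}, preprint, 2026, github.com/openai/math.
\bibitem{Pe} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).
\bibitem{St} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022).
\bibitem{Xu} G. Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\end{thebibliography}
\end{document}
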